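\documentclass[letterpaper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\LP}{\mathsf{LP}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\name}{\textsf{Port-LPR}}

\title{An LP-based $(3/4-\eps)$-Approximation for Weighted\\ Throughput Maximization in Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider weighted throughput maximization. Each job has a release time, a deadline, a processing time and a profit, and the task is to run a most profitable set of jobs without preemption. For one machine, the best published guarantee has been $1/2-\eps$ since 2000, even when quasi-polynomial time is allowed. We give a linear program and a rounding procedure that achieve $3/4-\eps$ in quasi-polynomial time, with no resource augmentation and no bound on the input numbers. The result holds for any number of identical machines and for any fixed number of unrelated machines, and the factor becomes $1-\eps$ when the time windows are laminar. For unsplittable flow on a path with time windows, the same algorithm raises the quasi-polynomial-time guarantee under capacity augmentation from $1/2-\eps$ to $3/4-\eps$. An example shows that the constant $3/4$ is exact for our rounding.
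\end{abstract}

\section{Introduction}

\emph{Throughput maximization} is one of the basic problems of scheduling. A machine is offered more work than it can do, every job must run without interruption inside its own time window, and the scheduler has to decide which jobs to take. The problem is strongly NP-hard on a single machine \cite{GJ77}. Jobs are rarely worth the same, so the natural objective is the total \emph{profit} of the completed jobs.

The unweighted problem, in which all profits are equal, has seen a long series of improvements. Chuzhoy, Ostrovsky and Rabani \cite{COR06} obtained a factor of $1-1/e-\eps$, and Im, Li and Moseley \cite{ILM20} obtained $0.644$. In 2026 the factor rose to $3/4-\eps$ \cite{AGTW26}, then to $13/17-\eps$ \cite{TX26}, and then to $11/12-\eps$ \cite{CKK26}. All of these algorithms run in polynomial time. The starting point of this line of work is to cut time into blocks that hold few jobs, and to pay for the cuts by counting the jobs they destroy. This accounting fails with profits, because one long and valuable job can compete with many short and cheap ones, and this can recur at many scales.

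\textbf{Prior Work and Our Results:} For the weighted problem, Bar-Noy, Guha, Naor and Schieber \cite{BGNS01} gave a $1/2$-approximation for polynomially bounded times. Bar-Noy et al.\ \cite{BBFNS01} and Berman and DasGupta \cite{BD00} obtained $1/2-\eps$ for arbitrary times. On $m$ identical machines the factor improves to essentially $1-(1+1/m)^{-m}<1-1/e$ \cite{BGNS01,BD00}, and a different algorithm has a factor that tends to one as $m$ grows \cite{ILM20}. For one machine we know of no published improvement on $1/2$, even in quasi-polynomial time; see the account in \cite{AGTW26}. The quasi-polynomial scheme of Im, Li, Moseley and Torng \cite{ILMT15} needs machines that are faster than those of the optimum.

Our main result is a $(3/4-\eps)$-approximation for the weighted problem. It uses no extra speed or machines and runs in time $2^{O_\eps(\log^4 n)}$ times a polynomial in the input length. It covers any number of identical machines and any fixed number of unrelated machines, and it is a $(1-\eps)$-approximation for laminar windows. We do not achieve polynomial running time.

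The algorithm also handles unsplittable flow on a path with time windows, where jobs have demands and share a capacity that varies over time. If capacities may be exceeded by a factor of $1+\eps$, Armbruster et al.\ \cite{AGHTW25} obtain $1/2-\eps$ in quasi-polynomial time, and $1-\eps$ when all windows are identical. In the same model we obtain $3/4-\eps$, and $1-\eps$ for all laminar windows.

\textbf{Our Techniques:} Our method resembles the one by which Derakhshan, Golrezaei and Paes Leme \cite{DGP19} passed the factor $1/2$ for personalized reserve prices. They observe that the revenue of an auction is determined by only two buyers. They write an LP over short partial solutions, called \emph{profiles}, tie the profiles together by consistency constraints, and round independently. The loss can then be bounded for one auction and one revenue threshold at a time.

At first sight a job has no such structure, since it may run anywhere in its window. Our main step is to change the solution space so that the profit of a job is determined at only two places, which we call its \emph{ports}. The ports are leaves of a shallow tree over the time line and sit at the two ends of the window. The nodes of the tree issue anonymous \emph{tickets} for machine time, and a job is scheduled when a suitable ticket reaches one of its ports. We show that a near-optimal schedule needs few distinct tickets at each node, so a whole path of the tree has a short profile. Our LP forbids serving a job twice \emph{conditionally on each profile at the node where the paths to its ports separate}. Below that node the two ports are rounded independently, which loses at most a quarter of the profit.

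\subsection{Other Related Work}

Several of our tools come from earlier work. Lemma~\ref{lem:group} is the linear grouping of Fernandez de la Vega and Lueker \cite{FL81}. Rounding the segments that pass through a common point follows Bansal et al.\ \cite{BCES06}. Recursive halving of the time line, with rounded placeholders handed to the subproblems, underlies the quasi-polynomial algorithms of \cite{ILMT15,AGHTW25}, and our tickets are a variant of this device.

Top-down rounding on a tree is due to Garg, Konjevod and Ravi \cite{GKR00}. Independence below a lowest common ancestor has been used for cut problems by Gupta, Talwar and Witmer \cite{GTW13} and by Lee, Nagarajan and Shen \cite{LNS16}. The factor $3/4$ for a job with two independent chances appears in the unweighted analyses of \cite{COR06,AGTW26}. Our contribution is a relaxation in which \emph{every} job has only two chances and these are conditionally independent, whatever the profits and lengths are. To handle times written in binary, we use a coloring theorem of Asinowski et al.\ \cite{A13}.

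Section~\ref{sec:pre} defines the problems and Section~\ref{sec:results} states the results. Section~\ref{sec:lp} builds the LP. Section~\ref{sec:alg} gives the algorithm and proves its guarantee. Sections~\ref{sec:tight} and~\ref{sec:gap} describe the limits of the method, and Section~\ref{sec:conclusion} lists open questions.

\section{Preliminaries and Problem Statement}\label{sec:pre}

In \emph{weighted throughput maximization} there are $n$ jobs and $c$ machine types, with $m_i$ machines of type $i$. Job $j$ has a window $[r_j,d_j)$. On type $i$ it has processing time $p_{ij}\ge1$ and profit $w_{ij}\ge0$. All numbers are integers written in binary. A schedule selects some jobs and runs each of them without interruption, on one machine and inside its window. A machine runs one job at a time. We maximize the total profit. Identical machines are the case $c=1$, and unrelated machines are the case where every $m_i$ is one. The windows are \emph{laminar} if any two of them are nested or disjoint.

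Most of our work is on a discrete problem that also allows demands. Time is divided into \emph{ticks} $1,\dots,T$, each with a positive length. A \emph{segment} is a set of consecutive ticks, and $\ell(S)$ is the total length of the ticks in $S$. There are $c$ resources, and resource $i$ has capacity $u_i(t)$ at tick $t$. Job $j$ has a segment $W_j$ as its window, a demand $q_j>0$, and numbers $p_{ij}$ and $w_{ij}$ as before. A schedule must obey two rules.
\begin{itemize}
\item Each selected job $j$ gets a resource $i$ and a segment $S_j\subseteq W_j$ with $\ell(S_j)\ge p_{ij}$. It earns $w_{ij}$.
\item For all $i$ and $t$, the jobs on resource $i$ whose segments contain $t$ have total demand at most $u_i(t)$.
\end{itemize}
We call this the \emph{tick problem}. We write $\OPT$ for its optimal value, $D$ for the number of distinct demands, and $N=n+T+c$. \emph{Unsplittable flow on a path with time windows} is the case of one resource and ticks of unit length, where the ticks are the edges of a path given in the input.

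Running times omit a factor polynomial in the input length, and $O_\eps(\cdot)$ hides factors that depend only on $\eps$. The guarantees of randomized algorithms refer to expected profit.

\section{Results and Techniques}\label{sec:results}

\begin{theorem}[Main Theorem]\label{thm:main}
For every fixed $\eps>0$, weighted throughput maximization has a randomized $(3/4-\eps)$-approximation algorithm with running time $2^{O_\eps(c\log^4(nc))}$. For laminar windows the factor is $1-\eps$.
\end{theorem}

\begin{theorem}[Unsplittable Flow]\label{thm:ufp}
For every fixed $\eps>0$, there is a randomized algorithm for unsplittable flow on a path with time windows that runs in time $2^{O_\eps(\log^5N)}$, exceeds no capacity by more than a factor of $1+\eps$, and earns at least $(3/4-\eps)\OPT$. For laminar windows it earns at least $(1-\eps)\OPT$. Here $\OPT$ refers to the original capacities.
\end{theorem}

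Both theorems follow from one statement about the tick problem.

\begin{theorem}[Tick Problem]\label{thm:tick}
For every fixed $\eps>0$, the tick problem has a randomized $(3/4-\eps)$-approximation algorithm with running time $2^{O_\eps(cD\log^4N)}$. For laminar windows the factor is $1-\eps$.
\end{theorem}

To prove Theorem~\ref{thm:tick}, we fix an integer $k\ge 7/\eps$ and construct an LP whose value is at least $(1-7/k)\OPT$. We then round its solution to a schedule that keeps $3/4$ of the LP value in expectation, and all of it in the laminar case. The reductions that give Theorems~\ref{thm:main} and~\ref{thm:ufp} are in Section~\ref{sec:factor}.

\section{Linear Program}\label{sec:lp}

We need a description of schedules that is short along every path of a tree and in which each job appears at no more than two leaves. We start with the tree.

\paragraph{Cells and ports.} The root is the set of all ticks. A set $X$ of at least two ticks is split by a segment $M_X$ into the children $X\cap M_X$ and $X\setminus M_X$, each with at most $2|X|/3$ ticks. We continue down to single ticks and call the resulting sets \emph{cells}. The \emph{home} of a segment is the smallest cell that contains it. A window \emph{cuts} a cell if it meets the cell but does not contain it.

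Each job receives one or two \emph{ports}, and each port is placed at some tick. Below every tick that has ports, we attach a balanced binary tree whose leaves are those ports. The complete tree has $H=O(\log N)$ levels.

\begin{lemma}[Ports]\label{lem:ports}
We can choose the segments $M_X$ and two ports per job so that every cell cut by $W_j$ has a port of $j$ below it. For laminar windows, one port per job is enough.
\end{lemma}

\begin{proof}
In general, let $M_X$ consist of the first $\lceil|X|/2\rceil$ ticks of $X$, so that all cells are segments. Place the ports of $j$ at the first and last ticks of $W_j$. A segment that meets $W_j$ and is not contained in it must contain one of these two ticks.

For laminar windows, extend the windows to a laminar family $\mathcal L$ of segments that contains the set of all ticks, and in which every member with at least two ticks is the disjoint union of two smaller members. To split $X$, walk down $\mathcal L$ from the top, always moving to the part that has the larger intersection with $X$. Let $M_X$ be the first member with $|X\cap M_X|\le2|X|/3$. Then $|X\cap M_X|>|X|/3$, so both children are small enough.

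A window $W_j$ contains $M_X$, is disjoint from it, or is contained in it. In the first two cases it does not cut $X\cap M_X$, and in the third it does not cut $X\setminus M_X$. Also, the parent of a cut cell is cut. So the cells cut by $W_j$ form a path that starts at the root. Place the port of $j$ at any tick of the last cell on this path, or anywhere if the path is empty.
\end{proof}

\paragraph{Boxes and tickets.} Below, $i$ is a resource and $q$ is one of the $D$ demands. A \emph{box} $(i,q,S)$ reserves $q$ units of resource $i$ along the segment $S$. Its home is the home of $S$. Tickets connect jobs to boxes, and they come in two forms.
\begin{itemize}
\item A \emph{floating ticket} is a tuple $(i,q,C,s)$, where $C$ is a cell and $s$ is a processing time from the input. Job $j$ \emph{accepts} it if $q_j=q$, $C\subseteq W_j$ and $p_{ij}\le s$. A box $(i,q,S)$ \emph{honors} it if $S\subseteq C$ and $\ell(S)\ge s$.
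\item A \emph{fixed ticket} is a tuple $(i,q,S)$, where $S$ is a segment. Job $j$ accepts it if $q_j=q$ and $\ell(S\cap W_j)\ge p_{ij}$. Only the box $(i,q,S)$ honors it.
\end{itemize}
In both cases, if $j$ accepts a ticket that the box $(i,q,S)$ honors, then
\begin{equation}\label{eq:fit}
q_j=q\qquad\text{and}\qquad \ell(S\cap W_j)\ge p_{ij}.
\end{equation}
Set $\Lambda=\lfloor\log_2(kn)\rfloor+1$ and $K=14k^2cD\Lambda$.

\begin{definition}[Simple Plans]\label{def:plan}
A \emph{simple plan} selects some jobs and gives each selected job $j$ a ticket $\tau_j$, a box $b_j$ and an issuing cell $v_j$, subject to the following conditions.
\begin{enumerate}
\item Job $j$ accepts $\tau_j$, and $b_j$ honors $\tau_j$.
\item The segment of $b_j$ is contained in $v_j$, and a port of $j$ lies below $v_j$.
\item The boxes, counted with multiplicity, respect all capacities.
\item Each cell issues at most $K$ distinct tickets and is the home of at most $K$ distinct boxes.
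\end{enumerate}
Job $j$ earns $w_{ij}$, where $i$ is the resource of $\tau_j$.
\end{definition}

\begin{lemma}[Simple Plans Suffice]\label{lem:simple}
Some simple plan earns at least $(1-7/k)\OPT$.
\end{lemma}

We defer the proof to Section~\ref{sec:simple}. The intuition is that jobs whose windows contain a common cell can trade places inside that cell, which lets us round their lengths without extra speed.

\paragraph{Profiles.} A simple plan can be produced from the root downward. Each node receives two multisets of tickets from its parent. The tickets in $A$ are waiting for a job, and those in $B$ are waiting for a box. Both multisets are empty at the root. A \emph{move} at node $v$ has four steps.
\begin{enumerate}
\item If $v$ is a cell, it issues a multiset of at most $n$ tickets, at most $K$ of them distinct. It adds this multiset to both $A$ and $B$.
\item If $v$ is a cell, it opens a multiset of at most $n$ boxes with home $v$, at most $K$ of them distinct. It removes from $B$ a multiset of tickets that can be matched one-to-one with these boxes so that each box honors its ticket. The matching itself is not recorded.
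\item If $v$ is a single tick $t$, then $B$ must now be empty. In addition, for each resource $i$, the boxes of that resource that contain $t$ and were opened at $v$ or its ancestors must have total demand at most $u_i(t)$.
\item If $v$ has children, it divides all of $A$ and $B$ among them. If $v$ is a leaf, then $A$ must be empty, except that a port of job $j$ may \emph{keep} a single ticket that $j$ accepts.
\end{enumerate}

\begin{definition}[Valid Profiles]
A \emph{valid profile} at node $v$ is a sequence of legal moves, one for each node on the path from the root to $v$. We write $\mathcal P_v$ for the set of these profiles, and $\pi'\succeq\pi$ if $\pi'$ extends or equals $\pi$. An \emph{outcome} picks a valid profile at every node so that the profile of each child extends that of its parent.
\end{definition}

Let $\mathcal Q_j$ be the set of valid profiles at the ports of $j$ in which the port keeps a ticket. For $\pi\in\mathcal Q_j$, let $\val(\pi)=w_{ij}$, where $i$ is the resource of that ticket. Let $a_j$ be the lowest common ancestor of the ports of $j$, or the port itself if there is only one.

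The LP has a variable $y_\pi\ge0$ for every valid profile, which stands for the probability that the profile occurs. The first two families of constraints make these probabilities consistent. The last one says that, given any profile at $a_j$, job $j$ keeps at most one ticket in expectation.
\begin{align}
\max\quad&\sum_j\sum_{\pi\in\mathcal Q_j}\val(\pi)\,y_\pi\tag{\textsf{Port-LP}}\label{LP}\\
\text{s.t.}\quad&\sum_{\pi\in\mathcal P_{\mathrm{root}}}y_\pi=1\label{eq:root}\\
&\sum_{\pi'\in\mathcal P_{v'}:\ \pi'\succeq\pi}y_{\pi'}=y_\pi&&\forall v,\ \forall\text{ children }v'\text{ of }v,\ \forall\pi\in\mathcal P_v\label{eq:flow}\\
&\sum_{\pi'\in\mathcal Q_j:\ \pi'\succeq\pi}y_{\pi'}\le y_\pi&&\forall j,\ \forall\pi\in\mathcal P_{a_j}.\label{eq:once}
\end{align}
We denote its optimal value by $\LP^\star$.

\begin{lemma}[Upper Bound on Profit]\label{lem:lp}
$(1-7/k)\OPT\le\LP^\star$.
\end{lemma}

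\begin{proof}
Take the plan of Lemma~\ref{lem:simple}. For each selected job $j$, issue $\tau_j$ at $v_j$. Send its copy in $A$ to a port of $j$ below $v_j$, and keep it there. Send its copy in $B$ to the home of $b_j$, which is $v_j$ or a descendant of $v_j$. Open $b_j$ there and remove the copy. By Definition~\ref{def:plan} all moves are legal, so we have an outcome. Set $y_\pi=1$ for its profiles and $y_\pi=0$ for all others. Constraints \eqref{eq:root} and \eqref{eq:flow} hold for every outcome, and \eqref{eq:once} holds because each job keeps at most one ticket. The objective value equals the profit of the plan.
\end{proof}

\begin{lemma}[Size of the LP]\label{lem:size}
\eqref{LP} can be written down and solved in time $N^{O(H^2K)}$.
\end{lemma}

\begin{proof}
There are $N^{O(1)}$ tickets and boxes, so a node has $N^{O(K)}$ choices of what to issue and what to open. A node holds at most $HK$ distinct tickets, each with multiplicity at most $Hn$. Hence there are $N^{O(HK)}$ ways to remove tickets and divide the rest among at most two children. Checking a move takes one bipartite matching and a comparison of loads. A profile has at most $H$ moves and the tree has $O(N)$ nodes. The LP therefore has $N^{O(H^2K)}$ variables and constraints.
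\end{proof}

\section{Port-based LP-rounding (Port-LPR) Algorithm}\label{sec:alg}

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
\textbf{Port-based LP-rounding (\name) Algorithm:}

\smallskip
Compute an optimal solution $y$ of \eqref{LP}.
\begin{itemize}
\item Rounding procedure: Draw the profile $\pi$ at the root with probability $y_\pi$. Once a node has drawn $\pi$, each of its children independently draws one of its own profiles $\pi'\succeq\pi$, with probability $y_{\pi'}/y_\pi$.
\item For each ticket $\tau$, pair the ports that keep $\tau$ with the boxes opened for $\tau$. A job that receives two boxes retains the more profitable one. If job $j$ retains $(i,q,S)$, run it on resource $i$ along $S\cap W_j$.
\end{itemize}
\end{minipage}}
\end{center}

By \eqref{eq:root} and \eqref{eq:flow}, every draw is from a probability distribution and only profiles with $y_\pi>0$ are drawn. So the procedure always produces an outcome. Multiplying the probabilities along a path shows that each profile $\pi$ occurs with probability $y_\pi$.

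Let $V_j$ be the largest value $\val(\pi)$ among the drawn profiles $\pi\in\mathcal Q_j$, and let $V_j=0$ if there are none. As in \cite{DGP19}, it is enough to compare the rounding with the LP for one term of the objective and one threshold at a time.

\begin{lemma}[Two Conditions]\label{lem:two}
Suppose that the following hold for some $\rho>0$.
\begin{enumerate}
\item For every outcome, \name{} returns a feasible schedule with profit $\sum_jV_j$.
\item For every job $j$ and every $\theta>0$,
\[
\Pr[V_j\ge\theta]\ \ge\ \rho\sum_{\pi\in\mathcal Q_j:\ \val(\pi)\ge\theta}y_\pi .
\]
\end{enumerate}
Then the expected profit of \name{} is at least $\rho\cdot\LP^\star$.
\end{lemma}

\begin{proof}
Integrating the second condition over $\theta\in(0,\infty)$ gives $\E[V_j]\ge\rho\sum_{\pi\in\mathcal Q_j}\val(\pi)y_\pi$. Sum over the jobs and apply the first condition.
\end{proof}

\begin{lemma}[First Condition Holds]\label{lem:first}
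For every outcome, \name{} returns a feasible schedule with profit $\sum_jV_j$.
\end{lemma}

\begin{proof}
At each cell, fix a matching as in step 2 of its move. This determines the ticket for which each box is opened. Now consider a ticket $\tau$. Every issued copy of $\tau$ enters both $A$ and $B$. The copy in $A$ travels to a leaf, where by step 4 it is kept by a port whose job accepts it. The copy in $B$ cannot pass a single tick, by step 3, so it is removed against a box that honors it. Thus the number of ports that keep $\tau$ equals the number of boxes opened for $\tau$, and the pairing exists.

By \eqref{eq:fit}, each job has the demand of its box, and $S\cap W_j$ is a long enough segment inside its window. A box that contains tick $t$ has its home on the path from the root to $t$. So step 3 at $t$ counts all such boxes, and the capacities are respected. Finally, a box has the same resource as its ticket, so job $j$ earns $V_j$.
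\end{proof}

\subsection{Bounding the Constant in the Second Condition}

\begin{lemma}[Second Condition]\label{lem:second}
The second condition of Lemma~\ref{lem:two} holds with $\rho=3/4$. If every job has one port, it holds with $\rho=1$.
\end{lemma}

\begin{proof}
With one port, the profiles in $\mathcal Q_j$ are mutually exclusive, and the condition holds with equality for $\rho=1$.

Suppose that $j$ has two ports. Condition on the profile $\pi$ drawn at $a_j$. Let $\alpha$ and $\beta$ be the conditional probabilities that the first and the second port, respectively, keep a ticket of value at least $\theta$. A profile $\pi'\succeq\pi$ has conditional probability $y_{\pi'}/y_\pi$. Therefore, by \eqref{eq:once},
\begin{equation}\label{eq:ab}
\alpha+\beta=\frac1{y_\pi}\sum_{\substack{\pi'\in\mathcal Q_j:\ \pi'\succeq\pi,\\ \val(\pi')\ge\theta}}y_{\pi'}\ \le\ 1 .
\end{equation}
The two ports are distinct leaves, so they lie in the subtrees of different children of $a_j$. Given $\pi$, these subtrees are sampled independently. Hence
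\[
\Pr[V_j\ge\theta\mid\pi]=\alpha+\beta-\alpha\beta\ \ge\ (\alpha+\beta)-\frac{(\alpha+\beta)^2}{4}\ \ge\ \frac34(\alpha+\beta).
\]
Multiply by $y_\pi$ and sum over all $\pi\in\mathcal P_{a_j}$ with $y_\pi>0$. Every $\pi'\in\mathcal Q_j$ with $y_{\pi'}>0$ extends exactly one such $\pi$, so \eqref{eq:ab} gives the claim.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:simple}}\label{sec:simple}

We use linear grouping \cite{FL81} in the following form.

\begin{lemma}[Grouping]\label{lem:group}
Let $F$ be a finite set in which each element $e$ has a real key $f(e)$. There are a subset $F'$ with $|F\setminus F'|\le|F|/k$, an injection $\phi:F'\to F$, and rounded keys $\hat f$ on $F'$ such that
\[
f(e)\le\hat f(e)\le f(\phi(e))\qquad\text{for all }e\in F'.
\]
The function $\hat f$ takes at most $2k$ values, and each of them is the key of an element of $F$.
\end{lemma}

\begin{proof}
Number the elements $1,\dots,|F|$ by non-increasing key and let $g=\lfloor|F|/k\rfloor$. If $g=0$, take $F'=F$, $\phi(e)=e$ and $\hat f=f$. Otherwise delete the first $g$ elements and put $\phi(e)=e-g$. Divide the list into consecutive runs of $g$ elements, the last of which may be shorter. Let $\hat f(e)$ be the key of the first element in the run of $e$. That element lies between $e-g$ and $e$, which gives both inequalities. Since $|F|<(g+1)k\le2gk$, there are at most $2k$ runs.
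\end{proof}

Start with an optimal schedule. We may assume that $\OPT>0$. Let $w^\star$ be the largest profit earned by one job, and discard all jobs that earn less than $w^\star/(kn)$. This loses at most $\OPT/k$. A remaining job that earns $w$ has \emph{class} $\lfloor\log_2(w^\star/w)\rfloor$, and there are at most $\Lambda$ classes. The \emph{kind} of a job consists of its resource, its demand and its class. There are at most $\kappa=cD\Lambda$ kinds. Profits within a kind differ by a factor of at most two. So in any set of jobs of one kind, deleting a $1/k$ fraction of the jobs loses at most a $2/k$ fraction of their profit.

\paragraph{Step 1: rounding the lengths.} Call job $j$ \emph{floating} if the home of its segment $S_j$ is contained in $W_j$, and \emph{fixed} otherwise. These labels do not change later. For a floating job, let $C_j$ be the largest cell with $S_j\subseteq C_j\subseteq W_j$.

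Partition the floating jobs by their kind and by $C_j$. Consider one part, with resource $i$, demand $q$ and cell $C$. Apply Lemma~\ref{lem:group} with keys $f(j)=p_{ij}$, and discard the deleted jobs. Give each remaining job $j$ the floating ticket $\tau_j=(i,q,C,\hat f(j))$, and move it to the segment that $\phi(j)$ occupied. Job $j$ accepts $\tau_j$. Its new segment lies in $C$ and has length at least $f(\phi(j))\ge\hat f(j)$. Since $\phi$ is injective and preserves the resource and the demand, no load increases. This step loses at most $2\,\OPT/k$.

Let the issuing cell $v_j$ of a floating job be the parent of $C_j$, or the root if $C_j$ is the root. In the first case $W_j$ cuts $v_j$, because $C_j$ is maximal. So in both cases a port of $j$ lies below $v_j$, by Lemma~\ref{lem:ports}. Let the issuing cell of a fixed job be the home of its segment. This cell is also cut by $W_j$, so it too has a port of $j$ below it.

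\paragraph{Step 2: rounding the segments.} Let $X$ be a cell with at least two ticks. A segment with home $X$ meets both children of $X$. It therefore contains consecutive ticks $z,z+1$ of which exactly one lies in $M_X$. Call such a pair a \emph{seam} of $X$. Since $M_X$ is a segment, $X$ has at most two seams. Assign every current segment with home $X$ to one seam that it contains.

Partition the remaining jobs, both floating and fixed, by their kind and by the home and seam of their current segment. If the home is a single tick, all segments in the part are equal and we leave them alone. Otherwise let the home be $X$ and the seam be $z,z+1$. Apply Lemma~\ref{lem:group} to the part twice, each time to the whole part. The first key is the negative of the first tick of the segment, and the second key is its last tick. Let $\phi_1$ and $\phi_2$ be the two injections. Discard every job deleted in either application, which loses at most $4\,\OPT/k$ over all parts. Extend the segment of each other job to its rounded first tick and its rounded last tick. Let $b_j$ be the box on the extended segment, with the resource and demand of $j$.

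The portion of an extended segment up to $z$ lies in an old segment of the part, and so does the portion from $z+1$ onward. Thus the extended segment lies in $X$. It contains the seam, so its home is still $X$.

Next we check the capacities. Suppose that $b_j$ contains a tick $t\le z$. The old segment of $\phi_1(j)$ starts no later than $b_j$ and contains $z$, so it contains $t$. Since $\phi_1$ is injective, the number of boxes of this part that contain $t$ is at most the number of its old segments that contain $t$. For $t\ge z+1$, the same argument applies with $\phi_2$. All jobs in the part have the same resource and demand, so no load increases.

\paragraph{The plan.} Give each fixed job the fixed ticket equal to its box. The job accepts this ticket because the box contains its original segment. The box of a floating job contains the segment from Step 1 and has the same home. It therefore lies in $C_j$ and honors $\tau_j$. In both cases the segment of the box lies in $v_j$. This proves the first three conditions of Definition~\ref{def:plan}.

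A cell has at most two seams, so it is the home of at most $2\kappa(2k)^2=8k^2\kappa$ distinct boxes. The same number bounds its distinct fixed tickets. A floating ticket issued at $v$ names a child of $v$, or $v$ itself if $v$ is the root, so there are at most $3\cdot2k\kappa$ distinct ones. Since $8k^2\kappa+6k\kappa\le K$, the fourth condition holds. The total loss is at most $(1+2+4)\OPT/k$. \qed

\subsection{Approximation Factor}\label{sec:factor}

\begin{proof}[Proof of Theorem~\ref{thm:tick}]
Take $k=\lceil7/\eps\rceil$. By Lemmas~\ref{lem:lp}, \ref{lem:two}, \ref{lem:first} and~\ref{lem:second}, the expected profit of \name{} is at least $\frac34(1-\eps)\OPT$. For laminar windows we use one port per job and obtain $(1-\eps)\OPT$. We have $H=O(\log N)$ and $K=O_\eps(cD\log N)$, so Lemma~\ref{lem:size} gives the running time.
\end{proof}

For Theorem~\ref{thm:main} we must reduce the number of possible start times, which can be exponential. We use the following result of Asinowski et al.\ \cite{A13}: \emph{every finite set of points in the plane with distinct first coordinates and distinct second coordinates can be colored with $k$ colors so that every rectangle $[a,b]\times(-\infty,h]$ with at least $3k-2$ of the points contains all $k$ colors.}

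\begin{lemma}[Few Start Times]\label{lem:start}
Given an instance of weighted throughput maximization with $n\ge2$ and an integer $k\ge1$, we can list a set $\Gamma$ of $(nc)^{O(k)}$ times such that some schedule starts all its jobs in $\Gamma$ and earns at least a $1-1/k$ fraction of the optimal profit.
\end{lemma}

\begin{proof}
We treat each machine of an optimal schedule separately. Number its jobs in the order in which they run, and write $p_j$ and $\sigma_j$ for their processing and start times. Rank them from longest to shortest, breaking ties arbitrarily, and apply the coloring result to the points $(j,\operatorname{rank}(j))$. In any range of at least $3k-2$ consecutive jobs, the $3k-2$ longest then contain every color. Delete the color with the least profit. This loses at most a $1/k$ fraction.

For a range $R$ of consecutive indices, let $\Delta(R)$ be the greatest processing time of a deleted job in $R$, or zero if there is none. At most $3k-3$ jobs of $R$ are longer than $\Delta(R)$. Let $\gamma(R)$ be the largest power of two that is at most $\max\{1,\Delta(R)/n\}$. Let $L(R)$ be the sum of the processing times of the surviving jobs of $R$, where each one that is at most $\Delta(R)$ is first rounded up to a multiple of $\gamma(R)$. This sum has two properties.
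\begin{enumerate}
\item[(a)] $L(R)\le\sum_{j\in R}p_j$, where the right side includes the deleted jobs. Indeed, if $\gamma(R)=1$ the rounding changes nothing, and otherwise it adds at most $n\gamma(R)\le\Delta(R)$.
\item[(b)] When $R$ grows, the contribution of a surviving job does not decrease. This is because $\Delta$ does not decrease and the new $\gamma$ is a multiple of the old one.
\end{enumerate}
Start each surviving job $j$ at
\[
\sigma'_j=\max_{a\le j}\ \bigl(r_a+L(\{a,\dots,j-1\})\bigr).
\]
Taking $a=j$ gives $\sigma'_j\ge r_j$. The original schedule satisfies $\sigma_j\ge r_a+p_a+\dots+p_{j-1}$ for all $a\le j$. So (a) gives $\sigma'_j\le\sigma_j$, and the deadline is met. For surviving jobs $j<j'$, use the index $a$ that attains $\sigma'_j$. Property (b) gives $\sigma'_{j'}\ge\sigma'_j+p_j$. The new schedule is therefore feasible.

Since $\Delta(R)<2n\gamma(R)$, each rounded term is at most $2n\gamma(R)$. Thus $\sigma'_j$ is the sum of a release time, at most $3k-3$ processing times, and a number $x\gamma$ with $x\in\{0,\dots,2n^2\}$. The value $\gamma$ is either one or is determined by a single processing time. Let $\Gamma$ be the set of all such sums.
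\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Mark all release times, all deadlines, all points of $\Gamma$, and all points $g+p_{ij}$ with $g\in\Gamma$. Let the ticks be the intervals between consecutive marks, so that $T=(nc)^{O(k)}$. Give every job demand one, and give resource $i$ capacity $m_i$ at every tick. Laminar windows stay laminar. By Lemma~\ref{lem:start}, the optimum of this tick problem is at least a $1-1/k$ fraction of the original optimum.

Conversely, intervals that cover each point at most $m_i$ times can be divided greedily among $m_i$ machines. So every tick schedule gives a machine schedule with the same profit, in which each job starts at the beginning of its segment. Apply Theorem~\ref{thm:tick} with $D=1$ and rescale $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ufp}]
Assume that $\eps\le1/2$. Round every demand up to a power of $1+\eps$ and multiply the capacities by $1+\eps$. The optimal schedule stays feasible. Put a job with rounded demand $q$ in \emph{band} $\lfloor\log_{n/\eps}q\rfloor$. For a shift $a\in\{0,\dots,k-1\}$, remove the bands congruent to $a$ modulo $k$. Some shift removes at most $\OPT/k$ from the optimal schedule, and we try all of them.

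The remaining jobs fall into at most $n$ nonempty groups, each made of the $k-1$ bands between two removed ones. A group has $D=O_\eps(\log n)$ distinct demands. Solve each group separately by Theorem~\ref{thm:tick}, with the full enlarged capacities, and take the union of the schedules. For the best shift, the optimal values of the groups sum to at least $(1-1/k)\OPT$.

It remains to bound the load at a tick $t$ with original capacity $u(t)$. Let $q$ be the largest rounded demand that uses $t$, so that $q\le(1+\eps)u(t)$. Its group contributes at most $(1+\eps)u(t)$. Every job of a lower group is separated from it by a removed band and has demand at most $\eps q/n$. These jobs contribute at most $\eps q$ in total. The load is therefore at most $(1+\eps)^2u(t)$. Rescaling $\eps$ completes the proof.
\end{proof}

\section{Tightness of the Analysis}\label{sec:tight}

\begin{theorem}[Tightness of the Analysis]\label{thm:tight}
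There are a single-machine instance and an optimal solution of \eqref{LP}, with two ports per job, on which \name{} earns exactly $\frac34\LP^\star=\frac34\OPT$ in expectation.
\end{theorem}

\begin{proof}
Take two ticks and two jobs whose windows contain both ticks. All lengths, demands, capacities and profits equal one, so $\OPT=2$. Constraints \eqref{eq:root} and \eqref{eq:once} give $\LP^\star\le2$. Each job has one port below each tick, so $a_j$ is the root.

Let the root issue nothing. Let each tick issue the fixed ticket for itself and open the matching box. Below each tick, send the ticket to either of the two ports with probability $1/2$. Constraint \eqref{eq:once} holds with equality and the objective value is two, so this solution is optimal. The rounding treats the two ticks independently. Each job therefore receives no ticket with probability $1/4$, and the expected profit is $3/2$.
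\end{proof}

\section{Integrality Gap}\label{sec:gap}

The proof of Lemma~\ref{lem:second} uses only a tree, profiles that extend one another, and two leaves per job. Call any such structure a \emph{two-port system}. Outcomes and \eqref{LP} are defined for it as before. The next theorem shows that no rounding beats $3/4$ on all two-port systems. Its example is not derived from a scheduling instance, so it leaves room for a rounding that uses more about schedules.

\begin{theorem}[Integrality Gap for Two-Port Systems]\label{thm:gap}
For every $\delta>0$ there is a two-port system in which every outcome satisfies $\sum_jV_j\le(3/4+\delta)\LP^\star$.
\end{theorem}

\begin{proof}
The root has one profile and $\nu$ children. Each child has two profiles, labelled $0$ and $1$. For each pair of children and each label $x$, create a job of unit profit with one port below each child of the pair. A port serves this job exactly when the child above it has label $x$.

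Giving each label probability $1/2$ is feasible, so $\LP^\star\ge\nu(\nu-1)$. In an outcome, a pair of children serves both of its jobs if their labels differ, and one job otherwise. At most $\nu^2/4$ pairs have different labels. So $\sum_jV_j\le\binom\nu2+\nu^2/4$, and the ratio of this bound to $\nu(\nu-1)$ tends to $3/4$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that weighted throughput maximization admits a $(3/4-\eps)$-approximation in quasi-polynomial time without resource augmentation, and a $(1-\eps)$-approximation for laminar windows. In particular, no factor below $3/4$ is NP-hard to achieve on identical machines, unless NP has randomized quasi-polynomial-time algorithms.

Two questions remain. The first is whether $3/4-\eps$ can be reached in polynomial time. Our profiles record an entire path of the tree, and the proof of Lemma~\ref{lem:second} depends on this record. The second is whether the weighted problem can match the better factors known for unit profits. When a job receives two boxes, \name{} leaves one of them empty. The algorithms of \cite{AGTW26,CKK26} give such space to other jobs, and doing so across different profits is a natural way to approach the remaining quarter.

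\end{document}
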